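\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cj}[2]{{}^{#1}#2}

\begin{document}

\title[Realizing surface groups by diffeomorphisms]{Realizing irreducible surface groups of mapping classes by diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every irreducible homomorphism from the fundamental group of a closed oriented surface to the mapping class group of a surface with non-empty boundary lifts to the group of smooth diffeomorphisms fixing the boundary. In particular, a surface bundle over a surface with irreducible monodromy and a section of self-intersection zero is flat.
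\end{abstract}
\maketitle

\section*{Introduction and notations}

Let $\Sigma=\Sigma_{g,n}$ be a compact connected oriented surface of genus $g$ with $n\geq1$ boundary components and $\chi(\Sigma)<0$. Write $\D_{g,n}$ for the group of its $C^\infty$ diffeomorphisms that are the identity near $\partial\Sigma$, and $\M_{g,n}=\pi_0(\D_{g,n})$ for its mapping class group.

For $g\geq1$, the presentation of Gervais \cite{Ge} accounts for all the relations which hold in $\D_{g,n}$ up to isotopy. The generalized Nielsen problem asks which relations can be made to hold exactly. They cannot all hold at once: for $g\geq2$ the mapping class group does not lift to the diffeomorphism group (see \cite{Mo,MT,ST}). The basic open case is that of the single relation defining the fundamental group $\pi$ of a closed oriented surface of genus $h\geq1$. For closed fibres, it is the question whether every surface bundle over a surface is flat, that is, carries a foliation transverse to the fibres \cite{BCS,MT}.

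Kotschick and Morita \cite{KM} proved that every such bundle becomes flat once enough trivial handles have been added to the base, and Bowden \cite{Bo} studied the same stabilization for bounded fibres. In the other direction, Bestvina, Church and Souto \cite{BCS} showed that the point-pushing surface group of a closed surface does not lift to the diffeomorphisms fixing the marked point. We lift surface groups without changing the base.

Call a homomorphism to $\M_{g,n}$ {\em irreducible} if its image preserves no isotopy class of non-empty essential multicurve. Here and below, an essential curve is neither trivial nor peripheral.

\begin{theorem}\label{main}
Every irreducible homomorphism $\rho:\pi\to\M_{g,n}$ lifts to a homomorphism $\pi\to\D_{g,n}$.
\end{theorem}

\begin{corollary}\label{cor}
{\rm (i)} An oriented bundle over a closed oriented surface, with closed fibre of genus at least $2$, is flat if it has irreducible monodromy and a section of self-intersection zero.

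{\rm (ii)} Every homomorphism $\pi\to\M_{0,n}$ lifts to $\D_{0,n}$.
\end{corollary}

\begin{remark}
The point-pushing group is irreducible, so by \cite{BCS} theorem~\ref{main} becomes false if the boundary is replaced by a marked point. Our results fall short of the whole flatness problem: we treat neither closed fibres without such a section, nor reducible homomorphisms when $g\geq1$.
\end{remark}

\noindent{\bf Notation.} Maps are composed from right to left, $[x,y]=xyx^{-1}y^{-1}$ and $\cj{y}{x}=yxy^{-1}$. Fix coordinates $(\theta,r)$ on a collar of each component of $\partial\Sigma=\{r=0\}$. A {\em permutation} of the collars is a map which permutes them and is the identity in these coordinates. Let $\widehat\D(\Sigma)$ be the group of diffeomorphisms equal to a permutation near $\partial\Sigma$, and $\widehat\M(\Sigma)$ its group of components. The interior of $\Sigma$ is a punctured surface $Y$, with mapping class group $\Mod(Y)$. The words periodic and pseudo-Anosov refer to images in $\Mod(Y)$. The {\em pieces} of a mapping class are the components of the complement of its canonical reduction system. For this theory we refer to \cite{FLP,Iv}.

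A pair $(a,b)$ in $\pi$ is {\em standard} if it is represented by two simple loops which meet only at the base point and cross there. It extends to a presentation
\begin{equation}\label{rel}
\pi=\bigl\langle a,b,c_i,d_i\ \big|\ aba^{-1}=bw\bigr\rangle,\qquad w=[c_1,d_1]\cdots[c_{h-1},d_{h-1}].
\end{equation}
We use two facts about standard pairs.

\begin{itemize}
\item[(S1)] For every $N$ the pair $(a^Nb,a)$ is standard, and (\ref{rel}) remains a presentation when $b$ is replaced by $a^Nb$.
\item[(S2)] The group $\pi$ is generated by $a$ and the elements $b'$ for which $(a,b')$ is standard. Indeed, if $x$ is some $c_i$ or $d_i$, one of $bx^{\pm1}$, $x^{\pm1}b$ is such an element.
\end{itemize}

Theorem~\ref{main} will be deduced from the following statement.

\begin{theorem}\label{pA}
Let $\rho:\pi\to\widehat\M(\Sigma)$ be a homomorphism whose image in $\Mod(Y)$ is not virtually cyclic. If some non-separating simple loop has pseudo-Anosov image, then $\rho$ lifts to $\widehat\D(\Sigma)$.
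\end{theorem}

An irreducible homomorphism need not send any simple loop to a pseudo-Anosov class. In section~\ref{s1} we create such a loop by making extra holes in $\Sigma$. Sections~\ref{s2} to~\ref{s4} prove theorem~\ref{pA}. We first choose lifts satisfying a transversality condition, then solve the relation with one homeomorphism by structural stability, and then smooth that homeomorphism, moving the resulting error to the boundary, where it can be cancelled. Section~\ref{s5} concludes.

\section{Pseudo-Anosov simple loops}\label{s1}

\begin{proposition}\label{loop}
Let $\rho:\pi\to\M_{g,n}$ be irreducible. There are a surface $\Sigma'$, obtained from $\Sigma$ by removing finitely many discs, and a homomorphism $\rho':\pi\to\widehat\M(\Sigma')$ which gives back $\rho$ when the discs are filled in, such that some non-separating simple loop has pseudo-Anosov image under $\rho'$.
\end{proposition}

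We use the subsurface projection distances $d_Z$. There is a constant $K$, exceeding the diameter of the projection of any multicurve, with the following properties. If $Z$ and $Z'$ overlap and a multicurve $\delta$ cuts both, then $d_Z(\delta,\partial Z')\leq K$ or $d_{Z'}(\delta,\partial Z)\leq K$ \cite{Be}. For given $\delta,\delta'$, only finitely many $Z$ satisfy $d_Z(\delta,\delta')>K$ \cite{MM}. Moreover, a pseudo-Anosov class of $Z$ has positive translation length on the curve graph of $Z$ \cite{MM}. The next argument is of the same kind as those of \cite{CLM}.

\begin{lemma}\label{enlarge}
Let $\Phi$ and $x$ be mapping classes fixing a puncture $p$. Suppose that $\Phi$ is pseudo-Anosov on its piece $Z$ at $p$, and that $xZ\neq Z$. For large $N$, the class $\psi=\Phi^Nx$ is pseudo-Anosov on its piece at $p$, and this piece strictly contains $Z$.
\end{lemma}

\begin{proof}
The subsurfaces $Z_j=\psi^jZ$ are homeomorphic and contain $p$, so any two are equal or overlap. Since $Z_{-1}=x^{-1}Z$ and $Z_1=\Phi^NxZ$, for large $N$ we have $d_{Z_i}(\partial Z_{i-1},\partial Z_{i+1})>3K$ for all $i$. We claim that
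\[
Z_i\neq Z_j\quad\hbox{and}\quad d_{Z_i}(\partial Z_{i+1},\partial Z_j)\leq K\qquad(i<j).
\]
This is clear for $j=i+1$. If it holds for $(i+1,j)$, then $d_{Z_{i+1}}(\partial Z_i,\partial Z_j)>K$. Hence $Z_i\neq Z_j$, and the inequality of \cite{Be} gives the claim for $(i,j)$.

Suppose that a $\psi$-invariant multicurve $\delta$ cuts $Z$. By \cite{Be} and invariance, either $d_{Z_i}(\delta,\partial Z_{i-1})\leq K$ for all $i$, or $d_{Z_i}(\delta,\partial Z_{i+1})\leq K$ for all $i$. In the first case $d_{Z_i}(\delta,\partial Z_0)>K$ for all $i<0$, which is impossible. The second case is symmetric.

So $Z$ lies in the piece of $\psi$ at $p$. This piece contains all the $Z_j$. As they are distinct, it is larger than $Z$ and $\psi$ is not periodic on it.
\end{proof}

\begin{proof}[Proof of proposition~\ref{loop}]
Fix a standard pair $(a,b)$ and a boundary component, with corresponding puncture $p$. Let $Z$ be the piece of $\rho(a)$ at $p$. If $Z\neq Y$, irreducibility and (S2) allow us to choose $b$ with $\rho(b)Z\neq Z$.

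\smallskip\noindent
a) We first find $\Sigma'$, $\rho'$ and a non-separating simple loop whose image is pseudo-Anosov on a piece containing $Z$ and all the new holes. If $\rho(a)$ is pseudo-Anosov on $Z$, take $\Sigma'=\Sigma$.

Otherwise $\rho(a)$ is periodic on $Z$, of some order $m\geq1$, and turns around $p$ by a rotation of order $m$. Represent the elements of $\M_{g,n}$ by maps which are the identity on a collar of our boundary component. Let $R$ be a diffeomorphism of the form $(\theta,r)\mapsto(\theta+\beta(r),r)$, where $\beta$ vanishes near the two ends of this collar and equals $1/m$ of a turn on its middle third. Remove $m$ discs from the middle third, cyclically permuted by $R$, and use $R$ to transport the coordinates around them. This gives $\Sigma'$. For every homomorphism $\kappa:\pi\to\mathbf Z$, the formula $\rho_0(x)=\rho(x)R^{\kappa(x)}$ defines a homomorphism to $\widehat\M(\Sigma')$ which gives back $\rho$. Choose $\kappa(a)$ so that $R^{\kappa(a)}$ cancels the fractional twist of $\rho(a)$ between $Z$ and the discs. Then $\rho_0(a)$ has a representative $a_0$ which is periodic on $Z$, up to and including the middle third.

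In the quotient $Z/\langle a_0\rangle$ with its branch points removed, push the image of the discs along a filling loop. By Kra's theorem \cite{Kr} the result is pseudo-Anosov. A power of it lifts to a diffeomorphism $u$ which is the identity on the discs, commutes with $a_0$, is pseudo-Anosov on $Z$ minus the discs, and is trivial in $\M_{g,n}$. Define $\rho'$ by $\rho'(b)=u^N\rho_0(b)$ and $\rho'=\rho_0$ on the other generators. Relation (\ref{rel}) is preserved.

If $Z\neq Y$, lemma~\ref{enlarge} shows that $b$ is the required loop for large $N$. If $Z=Y$, the class $u^N\rho_0(b)$ is pseudo-Anosov for large $N$, unless $\rho_0(b)$ sends the attracting lamination of $u$ to the repelling one. This can be avoided. Take three independent choices $u_1,u_2,u_3$. If it happened for both $u_1^ju_2^j$ and $u_1^ju_3^j$ for all large $j$, then in the limit $u_2$ and $u_3$ would have the same repelling lamination.

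\smallskip\noindent
b) Let $a'$ be a non-separating simple loop such that $\rho'(a')$ is pseudo-Anosov on a piece $Z'$ containing $Z$ and the new holes. The curves of $\partial Z'$ remain essential when the holes are filled in. So, if $Z'$ is not the whole surface, it is not invariant under $\rho'$. By (S2) there is a standard pair $(a',b')$ with $\rho'(b')Z'\neq Z'$. By (S1) and lemma~\ref{enlarge}, we may replace $a'$ by $a'^Nb'$ and $Z'$ by a strictly larger piece. After finitely many steps $Z'$ is the whole surface.
\end{proof}

\section{Lifts in transverse position}\label{s2}

In sections~\ref{s2} to~\ref{s4}, $\rho$ is as in theorem~\ref{pA}. An abelian group containing a pseudo-Anosov class is virtually cyclic, so $h\geq2$. We give $Y$ a complete hyperbolic metric of finite area.

We need Smale's ``derived from Anosov'' construction \cite{Sm}, in its pseudo-Anosov form \cite{BW}. Let $\varphi$ be pseudo-Anosov, with attracting and repelling geodesic laminations $\lambda^+,\lambda^-$. Let $\overline Y$ be the closed flat surface of $\varphi$, let $P$ consist of its singular points and the punctures, and let $\F$ be its vertical, contracted, foliation. The stabilizer $E$ of $\lambda^+$ in $\Mod(Y)$ acts affinely. It is the semidirect product of a finite group of isometries and the group generated by some $\varphi_0(x,y)=(\mu_0x,y/\mu_0)$ with $\mu_0>1$.

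Near $P$, replace $\varphi_0$ by
\[
A_0(x,y)=\bigl(\mu_0x,\ \gamma(r)y\bigr),\qquad r^2=x^2+y^2 .
\]
Here $\gamma$ is smooth and non-increasing, $\gamma=\mu_0$ near $0$, $\gamma=1/\mu_0$ beyond a small radius, $\gamma+r\gamma'>0$, and $\gamma'(r_1)<0$ at the point where $\gamma(r_1)=1$. The points of $P$ become sources, whose basins contain the discs $r<r_1$. Outside these discs the vertical derivative is less than $1$, except at the points $(\pm r_1,0)$, which also lie in the basins. So the complement $\Lambda$ of the basins is a hyperbolic attractor. The modification commutes with the finite group, so $E$ acts by diffeomorphisms preserving $\F$ and $\Lambda$. Write $A$ for the diffeomorphism corresponding to $\varphi$. We use the following standard properties.

\begin{itemize}
\item[(D1)] $A$ multiplies the transverse measure of $\F$ by a number $\mu>1$ and contracts $\F$ along $\Lambda$. The set $\Lambda$ attracts every compact subset of $\overline Y-P$. Near $P$, the map $A$ is an isometry followed by the dilation of ratio $\mu$.
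\item[(D2)] $\Lambda$ is the horizontal foliation split open along its singular leaves, a minimal lamination representing $\lambda^+$. Both $\Lambda$ and $\lambda^+$ are $C^1$-approximated by train tracks carrying $\lambda^+$, and $\Lambda$ can be smoothly isotoped $C^1$-close to any such track \cite{PH}.
\item[(D3)] The tangent field of $\Lambda$ extends to a $C^1$ line field near $\Lambda$ \cite[Appendix 1]{PT}.
\end{itemize}

Being transverse to $\F$ will always include avoiding $P$. Given representatives $C_i,D_i$ of $\rho(c_i),\rho(d_i)$, we put $W=\prod_i[C_i,D_i]$.

\begin{proposition}\label{trans}
There are a standard pair $(a,b)$ with $\varphi=\rho(a)$ pseudo-Anosov, a train track $\tau$ carrying $\lambda^+$, and smooth diffeomorphisms $B,C_i,D_i$ of $Y$ representing $\rho(b),\rho(c_i),\rho(d_i)$, such that $B(\tau)$ and $BW(\tau)$ are transverse to $\F$.
\end{proposition}

Let $\lambda\neq\nu$ be minimal filling laminations. Say that $\lambda$ is {\em adapted} to $\nu$ if, in the universal cover, every leaf of $\lambda$ which crosses a complementary region of $\nu$ enters and leaves it through adjacent sides.

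\begin{lemma}\label{adapted}
There is a standard pair $(a,b)$ with $\varphi=\rho(a)$ pseudo-Anosov such that $\lambda^+$ and $\rho(w)\lambda^+$ are adapted to $\nu=\rho(b)^{-1}\lambda^-$.
\end{lemma}

\begin{proof}
Among the non-separating simple loops with pseudo-Anosov image, choose $a$ so that the number $s$ of singular points of $\varphi$ in $Y$ is maximal. If $\rho(b)\lambda^+=\lambda^-$ for all standard pairs $(a,b)$, then by (S2) the image of $\rho$ preserves $\{\lambda^+,\lambda^-\}$ and is virtually cyclic. So we can choose $b$ with $\nu\neq\lambda^+$.

Let $q$ be the quadratic differential with horizontal foliation $\lambda^+$ and vertical foliation $\nu$. For large $N$, the class $\rho(a^Nb)$ is pseudo-Anosov, and its laminations converge projectively to $\lambda^+$ and $\nu$. A quadratic differential depends continuously on its two foliations \cite{GM}, and its number of distinct zeros in $Y$ is lower semicontinuous. By (S1) and maximality, $q$ has at most $s$ zeros in $Y$.

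Each of the $s$ unpunctured complementary regions of $\nu$ accounts for at least one zero. Hence each accounts for exactly one, the punctured regions account for none, and $q$ has no vertical saddle connection. A regular horizontal leaf therefore crosses a singular vertical leaf through one prong, from a sector to an adjacent one. Such leaves are dense, so $\lambda^+$ is adapted to $\nu$. Finally, $\rho(b^{-1}ab)$ sends $(\lambda^+,\nu)$ to $(\rho(w)\lambda^+,\nu)$.
\end{proof}

\begin{lemma}\label{fol}
The class $\rho(b)$ has a representative $B$ such that $B(\lambda^+)$ and $B(\rho(w)\lambda^+)$ are transverse to $\F$.
\end{lemma}

\begin{proof}
In a complementary region of $\nu$, the leaves of our two laminations form chords, each of which cuts off one vertex. Suppose the region is an ideal polygon. For each lamination, the part not cut off is a convex set meeting every side. The interiors of these two sets intersect, because a geodesic separating them would miss one of the sides. Choose a centre in the intersection. In a punctured region, take the cusp as centre.

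The geodesic rays from the centres to the vertices cut the regions into triangles, each with one side in $\nu$. A chord crosses exactly one ray, and it meets each of the two adjacent triangles in a segment starting on that side. Fill each triangle with smooth arcs which join the two ends of its side in $\nu$ and bound with it an increasing family of convex sets. A chord passes through the interior of each of these sets, so it is transverse to the arcs. The arcs, the rays and the leaves of $\nu$ are thus tangent to a continuous line field, defined away from the centres and transverse to the compact set $\lambda^+\cup\rho(w)\lambda^+$.

This is the measured foliation of $\nu$ with its singular leaves thickened. We turn it into that measured foliation by a change confined to a thin train track neighbourhood of $\nu$. Cut the triangles off deep in the spikes and give them a small transverse measure $\eta$. Replace $\nu$, along a branch of weight $\omega$, by a foliated band of width $\omega-2\eta$ nearly tangent to $\nu$. The line field changes arbitrarily little, so transversality is kept.

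The result represents $\nu$ and has no saddle connection. It is therefore carried to $\F$ by a homeomorphism in the class $\rho(b)$. By smoothing along the leaves, this homeomorphism can be taken to be a diffeomorphism outside small neighbourhoods of the centres. Extend it smoothly over those neighbourhoods.
\end{proof}

Let $\mathcal L$ be the finite set of laminations $\rho(x)\lambda^+$, where $x$ runs through the final segments of the word $w$, including the empty one. By (D2), choose for each $\ell\in\mathcal L$ a diffeomorphic image $\Lambda_\ell$ of $\Lambda$ which represents $\ell$ and whose leaves are uniformly $C^1$-close to those of $\ell$. Distinct members of $\mathcal L$ meet at angles bounded from below. So, for $\ell\neq m$ and good enough approximations, lifted leaves of $\Lambda_\ell$ and $\Lambda_m$ meet exactly when the corresponding geodesics do, and then once and transversally.

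\begin{lemma}\label{pair}
If a mapping class sends $\ell,m\in\mathcal L$ to $\ell',m'\in\mathcal L$, it has a $C^1$ representative sending $\Lambda_\ell$ to $\Lambda_{\ell'}$ and $\Lambda_m$ to $\Lambda_{m'}$.
\end{lemma}

\begin{proof}
Since $E$ preserves $\Lambda$, the class has representatives $u_1,u_2$ with $u_1\Lambda_\ell=\Lambda_{\ell'}$ and $u_2\Lambda_m=\Lambda_{m'}$. This settles the case $\ell=m$.

Otherwise, lift $u_1,u_2$ to the universal cover with the same action at infinity. For leaves $L$ of $\Lambda_\ell$ and $L'$ of $\Lambda_m$ which meet, put $F(L\cap L')=u_1L\cap u_2L'$. This defines a bijection $\Lambda_\ell\cap\Lambda_m\to\Lambda_{\ell'}\cap\Lambda_{m'}$ which respects the order of the crossing points on each leaf. In the product charts given by (D3), it is locally a product of two $C^1$ holonomy maps.

The set $\Lambda_\ell\cap\Lambda_m$ is compact and totally disconnected. Hence $F$ extends as a product map to finitely many disjoint boxes containing this set in their interiors. Outside the boxes, each lamination consists of finitely many bands disjoint from the other one. On a band of $\Lambda_\ell$, the map $F$ is given near both ends and acts on the leaves as $u_1$ does. Extend it by interpolating along the leaves, and treat $\Lambda_m$ in the same way.

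We obtain a $C^1$ immersion of a neighbourhood of $\Lambda_\ell\cup\Lambda_m$ which maps this union bijectively to $\Lambda_{\ell'}\cup\Lambda_{m'}$. It is an embedding on a smaller connected compact neighbourhood, it preserves the orientation, and it is homotopic to $u_1$. The complements of this neighbourhood and of its image consist of discs and punctured discs, over which $F$ extends.
\end{proof}

\begin{proof}[Proof of proposition~\ref{trans}]
Take $(a,b)$ and $B$ from lemmas~\ref{adapted} and~\ref{fol}. Choose the $\Lambda_\ell$ so that $B$ sends $\Lambda_{\lambda^+}$ and $\Lambda_{\rho(w)\lambda^+}$ transversally to $\F$. Each $c_i$ and each $d_i$ occurs exactly twice in $w$. So lemma~\ref{pair} provides $C^1$ representatives such that every letter of $w$ carries the lamination $\Lambda_\ell$ reached so far to the next one. Thus $W(\Lambda_{\lambda^+})=\Lambda_{\rho(w)\lambda^+}$. Take for $\tau$ a track sufficiently close to $\Lambda_{\lambda^+}$. The conclusion is a $C^1$-open condition, so we may approximate $C_i,D_i$ by smooth maps.
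\end{proof}

\section{A topological solution of the relation}\label{s3}

Let $\G$ be the group of diffeomorphisms of $\Sigma$ which, near $\partial\Sigma$, are a permutation followed by a dilation $(\theta,r)\mapsto(\theta,\mu^jr)$, with the same $j\in\mathbf Z$ on all collars. Its elements define classes in $\widehat\M(\Sigma)$. Let $\G_0$ be the identity component of the group of diffeomorphisms compactly supported in $Y$.

\begin{proposition}\label{top}
There are representatives $A,B,C_i,D_i\in\G$ of the images of the generators in {\rm(\ref{rel})}, with $j=1$ for $A$ and $j=0$ for the others, an integer $N>0$ and a compact set $K_0\subset Y$, such that
\[
f=A^NB,\qquad k=C_1D_1C_1^{-1}
\]
have the following properties.
\begin{itemize}
\item[(i)] There is a homeomorphism $H$ of $Y$, isotopic to the identity, such that $H(AfA^{-1})H^{-1}=fW$.
\item[(ii)] Every point of $Y$ can be carried into any given collar of $\partial\Sigma$ by finitely many applications of $f$, $f^{-1}$ and $k$, where $k$ is applied only at interior points of $K_0$.
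\end{itemize}
\end{proposition}

Both maps in (i) have the form $A^N\beta$, with $\beta=ABA^{-1}$ and $\beta=BW$. We shall join them by a path of structurally stable maps. Call a $C^1$ embedding $\beta$ of a neighbourhood of $\Lambda$ {\em transverse} if $\beta(\Lambda)$ is transverse to $\F$.

\begin{lemma}\label{path}
Two isotopic transverse diffeomorphisms $\beta_0,\beta_1$ of $Y$ are joined, on some neighbourhood of $\Lambda$, by a $C^1$-continuous path of transverse embeddings.
\end{lemma}

\begin{proof}
We work in the universal cover, with lifts related by the isotopy. Let $\varpi$ be the projection to the real tree dual to $\F$. It sends transversals to geodesics. For a leaf $L$ of $\Lambda$, the lines $\varpi\beta_0(L)$ and $\varpi\beta_1(L)$ are at bounded distance, hence equal. So for $x\in L$ there is a unique $\sigma(x)\in L$ with $\varpi\beta_1\sigma(x)=\varpi\beta_0(x)$.

The points $\beta_0(x)$ and $\beta_1\sigma(x)$ are joined by a vertical segment containing no singular point. On a regular leaf this is clear. On a singular leaf, both transversals pass between the same two sectors, and hence cross the same prong. Using a flow box around this segment, (D3) and the implicit function theorem, we extend $\sigma$ to a $C^1$ map near $\Lambda$. It slides points along the line field of (D3), with positive derivative along the leaves. Multiplying the sliding distance by $t\in[0,1]$ joins $\beta_1$ to $\beta_1\sigma$ without changing the image of $\Lambda$.

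Next, join $\beta_0$ to $\beta_1\sigma$ by moving at constant speed along the vertical segments. The horizontal coordinate does not change and both maps preserve the orientation. So the intermediate maps are immersions sending $\Lambda$ transversally to $\F$.

They are also injective on $\Lambda$. Indeed, two distinct points of $\Lambda$ whose images lie on one vertical leaf or prong belong to distinct leaves $L,L'$. Their order on it records on which side of $L$ the leaf $L'$ lies. This order is the same for $\beta_0$ and $\beta_1\sigma$, and so it persists. By compactness, all the maps in the two paths are embeddings on one neighbourhood of $\Lambda$.
\end{proof}

We use Robinson's structural stability theorem \cite{Ro} in the following form. Suppose that a $C^1$ diffeomorphism $F$ maps a compact subsurface $V$ into its interior, and that $\bigcap_{j\geq0}F^j(V)$ is hyperbolic. Then for $F'$ sufficiently $C^1$-close to $F$ there is a topological embedding $\iota$ of $V$, close to the inclusion, with $\iota F=F'\iota$.

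\begin{lemma}\label{conj}
Let $\beta_0,\beta_1\in\G$ be transverse, isotopic on $Y$, and equal to permutations near $\partial\Sigma$. For large $N$, the maps $A^N\beta_0$ and $A^N\beta_1$ are conjugate by a homeomorphism of $Y$ isotopic to the identity. The lower bound on $N$ depends only on the restriction of each $\beta_i$ to a neighbourhood of $\Lambda\cup\beta_i^{-1}(P\cap Y)\cup\partial\Sigma$.
\end{lemma}

\begin{proof}
Let $\beta_t$ be the path of lemma~\ref{path}. Let $V$ be a small compact neighbourhood of $\Lambda$, whose complement in $\overline Y$ is a union of discs $\Delta_p$, $p\in P$, each relatively compact in the basin of $p$. Choose on $V$ a thin cone field around the line field of (D3), which every $D\beta_t$ sends transversally to $\F$.

Put $F_t=A^N\beta_t$. By (D1), for large $N$ and all $t$, the map $F_t$ sends $V$ into its interior and the cones strictly into themselves. It stretches vectors in the cones by at least $c\mu^N$. Its Jacobian is at most $c'\mu^N\zeta^N$, where $c,c'>0$ and $\zeta<1$ do not depend on $N$. Thus the maximal invariant set of $F_t$ in $V$ is hyperbolic. By structural stability and the compactness of $[0,1]$, the maps $F_0$ and $F_1$ are conjugate on neighbourhoods of these attractors, by a map homotopic in $Y$ to the inclusion. Iteration extends it to a conjugacy between their basins of attraction.

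Each of these two basins is $Y$ minus a finite set. Indeed, let $i\in\{0,1\}$ and let $N$ be large. For $p\in Y$, the map $F_i^{-1}$ contracts $\Delta_p$ into a small neighbourhood of a point of $\beta_i^{-1}(P)$, and this point lies outside $V$. For a puncture $p$, it sends $\Delta_p-\{p\}$ into a collar in which its iterates converge to $\partial\Sigma$. So the only points whose forward orbits miss $V$ are finitely many periodic sources.

An end of a basin is a puncture of $Y$ exactly when a loop around it is non-trivial in $Y$. Hence the conjugacy extends to a homeomorphism of $Y$. It is homotopic to the inclusion on a subsurface which fills $Y$, so it is isotopic to the identity.
\end{proof}

\begin{proof}[Proof of proposition~\ref{top}]
a) Start from proposition~\ref{trans}, and put $Q=B^{-1}(P\cap Y)$. Perturb $D_1$ slightly, and then $B$, so as to be in general position:
\begin{itemize}
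\item $\tau$ and $k\tau$ cross transversally (they do meet, since both fill);
\item $\tau\cap k^{-1}\tau\cap k^{-2}\tau=\emptyset$;
\item $k(Q)$ is disjoint from $Q\cup\tau\cup W\tau$.
\end{itemize}
By (D2), a diffeomorphism $J$ isotopic to the identity brings $\Lambda$ as close to $\tau$ as we wish. Transport $A,\F,\Lambda,P$ by $J$ and replace $B$ by $JB$. This does not change $B^{-1}\F$ or $Q$. We may therefore assume that $B$ and $BW$ are transverse, and that the three conditions hold with $\Lambda$ in place of $\tau$. Then $ABA^{-1}$ is transverse too, and it is isotopic to $BW$ by (\ref{rel}).

These conditions, and the path of lemma~\ref{path}, involve only a compact part of $Y$. Identify the collar coordinates with polar coordinates at the punctures. Modify our maps outside a large compact set so that they lie in $\G$ and represent the given classes of $\widehat\M(\Sigma)$. For $A$, it is enough to vary the angle of rotation as a function of $r$ very near the boundary. This affects neither the basins nor the forward orbits used in lemma~\ref{conj}.

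\smallskip\noindent
b) Let $\Omega\subset Y$ be the union of the basins of the punctures under $A^{-1}$. The boundary leaves of $\Omega$ are dense in $\Lambda$, and $k\Lambda$ crosses $\Lambda$. So there is a small closed disc $O$, centred on $\Lambda$, with $k(O)\subset\Omega$.

Choose disjoint open discs $U_q\ni k(q)$, for $q\in Q$, with closures disjoint from $Q\cup\Lambda\cup W\Lambda$. Choose closed discs $X_q$ around the points $q$, with $k(X_q)\subset U_q$. For large $N$, the set $A^NB(U_q)$ contains a long arc close to a leaf of $\Lambda$. By minimality it meets the interior of $O$. Compose $B$ on the right with a diffeomorphism supported in the $U_q$, so that
\[
fk(X_q)\subset O\qquad(q\in Q).
\]
This last change depends on $N$, but it does not affect the restrictions which determine the bound in lemma~\ref{conj}. That lemma gives (i) for large $N$.

\smallskip\noindent
c) Fix, independently of $N$, a compact neighbourhood $V$ of $\Lambda$ such that $V\cap k^{-1}V\cap k^{-2}V=\emptyset$. At most two applications of $k$, at points of $V$, take any point out of $V$. For large $N$, the map $f^{-1}$ then takes it either into some $X_q$, or into a collar in which the iterates of $f^{-1}$ converge to $\partial\Sigma$. In the first case, $kfk$ takes it into the compact subset $k(O)$ of $\Omega$, which $f^{-1}$ sends into that collar when $N$ is large. This proves (ii), with $K_0$ a compact neighbourhood of $V\cup O\cup\bigcup_qX_q$.
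\end{proof}

\section{Proof of theorem~\ref{pA}}\label{s4}

We keep the notation of proposition~\ref{top}. Let $\CC=\{0<r<r_0\}$ be a union of collars, with closure disjoint from $K_0$, on which $C_1$ and $D_1$ are permutations.

Call a sequence $(z_j)$ in $\G_0$ {\em small} if its supports lie in one compact subset of $Y$ and $z_j\to\id$ uniformly. No condition is put on derivatives. Say that it is {\em located} in a compact set $L$ if its supports eventually lie in every neighbourhood of $L$. Conjugating by another small sequence preserves both properties.

We use the local extension theorem of Edwards and Kirby \cite{EK}, together with the relative smoothing of surface homeomorphisms \cite{Mu}. They imply that a diffeomorphism sufficiently $C^0$-close to the identity near a compact set $L$ agrees on $L$ with a $C^0$-small element of $\G_0$ supported near $L$. Their relative form gives the usual fragmentation property: if the interiors of compact sets $L_1,\dots,L_s$ cover $L$, then a small sequence located in $L$ is, for large $j$, a product of small sequences located in $L_1,\dots,L_s$.

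\begin{lemma}\label{move}
For every small sequence $(e_j)$ there are small sequences $(u_j)$, $(v_j)$, $(\varepsilon_j)$ such that, for large $j$,
\[
f\,e_j\,k=\cj{u_j}{f}\ \varepsilon_j\ \cj{v_j}{k},
\]
where $(v_j)$ is located in $K_0$ and $(\varepsilon_j)$ in a compact subset of $\CC$.
\end{lemma}

\begin{proof}
The following identities hold in any group:
\begin{align*}
fz&=\cj{u}{f}\cdot u,\quad\hbox{where }u=\cj{f}{z},\\
fz&=\cj{z^{-1}}{f}\cdot\cj{z^{-1}f^{-1}}{z},\\
zk&=\cj{zk}{z}\cdot\cj{z}{k}.
\end{align*}
Consider an expression $f_j\,z^1_j\cdots z^s_j\,k_j$, where the $(z^i_j)$ are small, and $f_j,k_j$ are conjugates of $f,k$ by small sequences. Any middle factor can be brought next to $f_j$ or next to $k_j$, at the cost of conjugating other middle factors by it. This does not change their locations. The identities then replace a factor located in $L$ by one located in $f(L)$, $f^{-1}(L)$ or $k(L)$, without changing the form or the value of the expression. Only the last move alters $k_j$, and it conjugates $k_j$ by a sequence located in $L$.

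By proposition~\ref{top}(ii), every point has a compact neighbourhood which is carried into $\CC$ by one finite sequence of such moves, with $k$ applied only inside $K_0$. Fragment $(e_j)$ with respect to finitely many of these neighbourhoods, and move the factors one after the other.
\end{proof}

The next lemma relies on the displacement argument of Burago, Ivanov and Polterovich \cite{BIP}.

\begin{lemma}\label{collar}
Let $C,D\in\G$ be permutations on $\CC$, let $F\in\G$ have a dilation of ratio greater than $1$ near $\partial\Sigma$, and let $e\in\G_0$ be supported in $\CC$. There are $u,v,v'\in\G_0$ such that
\[
F\,e\,[C,D]=\cj{u}{F}\ [vC,v'D].
\]
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the identity component of the group of compactly supported diffeomorphisms of $S^1\times(0,r_0)$. It is perfect \cite{Th}. The group $\mathcal H^n$ acts on $\CC$. It contains $e$, because the boundary twists are independent in $\M_{g,n}$. We shall use repeatedly that a product of commutators $[x_i,y_i]$ is a commutator if different pairs $(x_i,y_i)$ have disjoint supports.

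\smallskip\noindent
a) Choose one collar in each cycle of the permutation $[C,D]$. For $y\in\mathcal H^n$, the first return maps of $y[C,D]$ to the chosen collars are elements of $\mathcal H$, which we call the {\em cycle products} of $y$. Their conjugacy classes determine $y[C,D]$ up to conjugacy by $\mathcal H^n$. We claim that if all of them are commutators, then $y[C,D]=[vC,v'D]$ for some $v,v'\in\mathcal H^n$.

The permutations $C,D$ define an $n$-sheeted covering of the one-holed torus. Up to conjugacy, the pairs $(vC,v'D)$ are the flat $\mathcal H$-bundles over this covering surface, and the cycle products are the boundary holonomies. Every component of the covering surface has positive genus. The prescribed commutators can be conjugated into disjoint annuli, and their product is then a single commutator. So they are the boundary holonomies of a flat bundle, and the claim follows.

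\smallskip\noindent
b) Choose $r_2>0$ below the supports of the cycle products of $e$, so small that $F^{-1}$ has its boundary form on $\{r<2r_2\}$. Let $I=\{r_2<r<r_3\}$ be so thin that the sets $F^{-i}(I)$, $i\geq1$, are pairwise disjoint and lie in $\{r<r_2\}$. Choose a radial map $G\in\mathcal H$, supported in $\{r\geq r_2\}$, which carries the supports of the cycle products into $I$. Let $m$ be the order of the permutation induced by $F$.

Let $x$ be a cycle product, regarded as a map of its chosen collar. By perfectness, $\cj{G}{x}=z_s\cdots z_1$, where the $z_l$ are commutators of elements of $\mathcal H$ supported in $I$. Put $y_i=(z_s\cdots z_{l+1})^{-1}$ for $ml\leq i<m(l+1)$ and $0\leq l<s$, and put
\[
u=\prod_{i=0}^{ms-1}\cj{F^{-i}}{y_i}.
\]
The factors have disjoint supports, and
\[
U:=\cj{F^{-1}}{u}\cdot u^{-1}=\cj{G}{x}\cdot Z^{-1},\qquad\hbox{where}\quad Z=\prod_{l=1}^s\cj{F^{-ml}}{z_l}.
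\]
Thus $U$ is supported in the chosen collar. Moreover $U^{-1}x=Z\,[G,x^{-1}]$ is a product of commutators with disjoint supports, hence a commutator.

Do this for all the cycles, and multiply the resulting elements $u$, and likewise the $U$; their supports are disjoint. Then $FU=\cj{u}{F}$, and all cycle products of $U^{-1}e$ are commutators. Apply a) to $y=U^{-1}e$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{pA}]
Choose $H_j\in\G_0$ converging to $H$ uniformly on compact subsets of $Y$. Put $t_j=H_jA$ and define $e_j$ by
\[
t_j\,f\,t_j^{-1}=f\,e_j\,W .
\]
Relation (\ref{rel}) holds near $\partial\Sigma$ and in $\widehat\M(\Sigma)$, so $e_j\in\G_0$. By proposition~\ref{top}(i), $e_j\to\id$ uniformly on compact subsets of $Y$. Hence, for large $j$, we can write $e_j=e_j'e_j''$, where $(e_j'')$ is small and $e_j'$ is supported in $\{0<r<r_0/2\}$.

Apply lemma~\ref{move} to $(e_j'')$ and put $f_j=\cj{u_j}{f}$. Then
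\[
f\,e_j\,k=f_j\,\bar e_j\ \cj{v_j}{k},\qquad\hbox{where}\quad \bar e_j=\bigl(\cj{f_j^{-1}f}{e_j'}\bigr)\,\varepsilon_j .
\]
Fix $j$ so large that $\bar e_j$ is supported in $\CC$ and $v_j$ is the identity on $\CC$. Since $\cj{v_j}{k}\,D_1^{-1}=[v_jC_1,D_1]$, we have
\[
t_j\,f\,t_j^{-1}=f_j\,\bar e_j\,[v_jC_1,D_1]\prod_{i\geq2}[C_i,D_i].
\]
By lemma~\ref{collar}, the right-hand side equals $f'\,[C_1',D_1']\prod_{i\geq2}[C_i,D_i]$, where $f'=\cj{u}{f}$ for some $u\in\G_0$, $C_1'\in\G_0C_1$ and $D_1'\in\G_0D_1$. With $t'=t_ju^{-1}$, this reads
\[
t'f't'^{-1}=f'\,[C_1',D_1']\prod_{i\geq2}[C_i,D_i].
\]
By (S1), sending $a$ to $t'$ and $a^Nb$ to $f'$, and using these representatives for the other generators, defines a lift of $\rho$ to $\G$.

Near $\partial\Sigma$, this lift acts by permutations and by the flow of $r\,\partial/\partial r$, for times given by a homomorphism $\pi\to\mathbf R$. Attach external collars $\{-1\leq r\leq0\}$, and extend the vector field so that it vanishes near $r=-1$. The same formula extends the action, which now takes its values in $\widehat\D(\Sigma)$.
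\end{proof}

\section{Proof of theorem~\ref{main}}\label{s5}

One case is not covered by theorem~\ref{pA}.

\begin{lemma}\label{elem}
Theorem~\ref{main} holds if the image $\Gamma$ of $\rho$ in $\Mod(Y)$ is virtually cyclic.
\end{lemma}

\begin{proof}
If $\Gamma$ is finite, it fixes a point of Teichm\"uller space \cite{Ke}. Otherwise it has an infinite cyclic normal subgroup. The canonical reduction system of this subgroup is $\Gamma$-invariant, hence empty, and so $\Gamma$ preserves the axis of a pseudo-Anosov class.

Over this point or line, consider the universal family of hyperbolic surfaces, truncated along horocycles of a fixed small length. The group $\Gamma$ acts properly on it. Choose an invariant connection which, near the boundary, preserves the horocycles and their length elements. It is flat because the base has dimension at most one. We obtain an action of $\Gamma$, and hence of $\pi$, on $\Sigma$, by diffeomorphisms which are rotations on the collars.

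Attach a further collar to each boundary component. Extend the action of $x\in\pi$ over it by rotations whose angle goes from a real lift $\theta_i(x)$ of the given angle to $0$, using one fixed cut-off function. Exactly one choice of the lifts $\theta_i(x)$ makes the extension represent $\rho(x)$. By uniqueness each $\theta_i$ is a homomorphism, so the extensions form the required lift.
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}]
By lemma~\ref{elem}, we may assume that the image of $\rho$ in $\Mod(Y)$ is not virtually cyclic. The homomorphism $\rho'$ of proposition~\ref{loop} then satisfies the hypotheses of theorem~\ref{pA}, and lifts to $\widehat\D(\Sigma')$. This lift is the identity near $\partial\Sigma$ and acts by permutations around the new holes. It therefore extends over the discs, to a lift of $\rho$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor}]
(i) A bundle over the sphere is trivial, so we may assume that the base has positive genus. A trivialization of the normal bundle of the section lifts the monodromy to $\M_{g,1}$. This lift is irreducible, since essential curves of $\Sigma_{g,1}$ stay essential in the closed surface. Apply theorem~\ref{main} and extend by the identity over a disc. The flat bundle so obtained has the given monodromy, so it is the given bundle \cite{EE}.

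(ii) We use induction on $n$. By theorem~\ref{main}, we may assume that $\rho$ preserves a multicurve. Its components induce distinct partitions of the set of boundary circles, so each one is preserved together with its two sides. Cut along one of them, $c$, to obtain $\Sigma_{0,n'}$ and $\Sigma_{0,n''}$ with $3\leq n',n''<n$. The product $\M_{0,n'}\times\M_{0,n''}$ is a central extension of the stabilizer of $c$, with kernel generated by the difference of the two twists about $c$. This extension splits: capping $\Sigma_{0,n'}$ to an annulus with $c$ as a boundary component gives a homomorphism to $\mathbf Z$ which sends the twist about $c$ to $1$. So $\rho$ lifts to the product. Apply the induction hypothesis to both factors and glue.
\end{proof}

\begin{thebibliography}{BCS}

\bibitem[Be]{Be} J. Behrstock, {\em Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

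\bibitem[BCS]{BCS} M. Bestvina, T. Church and J. Souto, {\em Some groups of mapping classes not realized by diffeomorphisms}, Comment. Math. Helv. 88 (2013).

\bibitem[BW]{BW} J. Birman and R. Williams, {\em Knotted periodic orbits in dynamical systems II}, Contemp. Math. 20 (1983).

\bibitem[Bo]{Bo} J. Bowden, {\em Flat structures on surface bundles}, Algebr. Geom. Topol. 11 (2011).

\bibitem[BIP]{BIP} D. Burago, S. Ivanov and L. Polterovich, {\em Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).

\bibitem[CLM]{CLM} M. Clay, C. Leininger and J. Mangahas, {\em The geometry of right-angled Artin subgroups of mapping class groups}, Groups Geom. Dyn. 6 (2012).

\bibitem[EE]{EE} C. Earle and J. Eells, {\em A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. 3 (1969).

\bibitem[EK]{EK} R. Edwards and R. Kirby, {\em Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

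\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, {\em Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[GM]{GM} F. Gardiner and H. Masur, {\em Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem[Ge]{Ge} S. Gervais, {\em A finite presentation of the mapping class group of an oriented surface}, arXiv preprint (1998); published version in Topology 40 (2001).

\bibitem[Iv]{Iv} N. Ivanov, {\em Subgroups of Teichm\"uller modular groups}, Amer. Math. Soc., 1992.

\bibitem[Ke]{Ke} S. Kerckhoff, {\em The Nielsen realization problem}, Ann. of Math. 117 (1983).

\bibitem[KM]{KM} D. Kotschick and S. Morita, {\em Signatures of foliated surface bundles and the symplectomorphism groups of surfaces}, Topology 44 (2005).

\bibitem[Kr]{Kr} I. Kra, {\em On the Nielsen--Thurston--Bers type of some self-maps of Riemann surfaces}, Acta Math. 146 (1981).

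\bibitem[MT]{MT} K. Mann and B. Tshishiku, {\em Realization problems for diffeomorphism groups}, arXiv:1802.00490.

\bibitem[MM]{MM} H. Masur and Y. Minsky, {\em Geometry of the complex of curves I, II}, Invent. Math. 138 (1999) and Geom. Funct. Anal. 10 (2000).

\bibitem[Mo]{Mo} S. Morita, {\em Characteristic classes of surface bundles}, Invent. Math. 90 (1987).

\bibitem[Mu]{Mu} J. Munkres, {\em Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. 72 (1960).

\bibitem[PT]{PT} J. Palis and F. Takens, {\em Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge Univ. Press, 1993.

\bibitem[PH]{PH} R. Penner and J. Harer, {\em Combinatorics of train tracks}, Princeton Univ. Press, 1992.

\bibitem[Ro]{Ro} C. Robinson, {\em Structural stability of $C^1$ diffeomorphisms}, J. Differential Equations 22 (1976).

\bibitem[ST]{ST} N. Salter and B. Tshishiku, {\em On the non-realizability of braid groups by diffeomorphisms}, Bull. London Math. Soc. 48 (2016).

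\bibitem[Sm]{Sm} S. Smale, {\em Differentiable dynamical systems}, Bull. Amer. Math. Soc. 73 (1967).

\bibitem[Th]{Th} W. Thurston, {\em Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974).

\end{thebibliography}

\end{document}
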